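# Type I singularity formation for the heat flow of the $H$-system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the heat flow of the $H$-system with constant mean curvature,
$$u_t=\Delta u-2u_{x_1}\wedge u_{x_2},$$
has finite-time singularities of type I, in which no bubble forms and the Dirichlet energy tends to infinity. They are modelled on an infinite sequence of solutions that are self-similar in the domain and drift in the target. They can be placed at any finite set of points, in the plane or in a smooth bounded domain with any smooth boundary data. The drift speeds are selected by an exponentially small effect, governed by a complex zero of the Bessel combination $I_0-I_1$.

## 1. Introduction and main results

A conformal immersion $u$ of a planar domain into $\mathbb R^3$ has constant mean curvature one when it solves the $H$-system $\Delta u=2u_{x_1}\wedge u_{x_2}$. This is the Euler–Lagrange equation of
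$$E_H[u]=\frac12\int|\nabla u|^2+\frac23\int u\cdot(u_{x_1}\wedge u_{x_2}),$$
one of the conformally invariant functionals treated by Rivière [15]. Its finite-energy entire solutions, the $H$-bubbles, were classified by Brezis and Coron [3]. We study the gradient flow
$$u_t=\Delta u+\mathcal N(u),\qquad \mathcal N(u):=-2u_{x_1}\wedge u_{x_2}.\tag{1.1}$$

Struwe [18] used this flow for a free boundary problem. Existence results under smallness or isoperimetric conditions are due to Rey [14], Bögelein–Duzaar–Scheven [1] and Cheng–Lin–Zhou [5]. Assuming an inequality for the Dirichlet energy, Chen–Levine [4] and Zheng [20] showed that singularities arise by bubbling. Huang–Tan–Wang [10] and Li [12] gave criteria for blow-up, without describing the singularity. Sire, Wei, Zheng and Zhou [16] constructed a singularity in which one $H$-bubble concentrates at the type II scale $(T-t)|\log(T-t)|^{-2}$.

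These results leave open whether bubbling is the only local mechanism of blow-up. For the two-dimensional harmonic map flow it is [17], and there is reason to expect the same of (1.1). Suppose that $U(x/\sqrt{T-t})$ is a solution with $\nabla U$ bounded. Testing the equation against $e^{-|y|^2/4}\,y\cdot\nabla U$ removes the nonlinear term and gives $\int|y|^2|\nabla U|^2e^{-|y|^2/4}=0$. So there are no nonconstant backward self-similar solutions in the usual sense.

However, (1.1) also commutes with translations of the target. Our first result shows that this is enough to produce self-similar blow-up.

**Theorem 1.1 (Self-similar solutions with drift).** *There are $\kappa>0$, an increasing sequence $b_n=\kappa n+O(\log n)$, $n\ge n_0$, and real analytic maps*
$$U_n(y)=\Big(F_n(|y|)\frac{y}{|y|},\ G_n(|y|)\Big):\mathbb R^2\to\mathbb R^3$$
*such that*
$$u^*(x,t)=U_n\Big(\frac{x}{\sqrt{T-t}}\Big)+\frac{b_n}{2}\log(T-t)\,e_3\tag{1.2}$$
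*solves (1.1) in $\mathbb R^2\times(-\infty,T)$. As $r=|y|\to\infty$,*
$$F_n=A_n+O(r^{-2}),\qquad G_n=b_n\log r+O(r^{-2}),\qquad|\nabla U_n|^2=\frac{A_n^2+b_n^2}{r^2}+O(r^{-4}).$$
*Here $A_n=\frac12j_1b_n+O(1)$, where $j_1$ is the first positive zero of the Bessel function $J_0$.*

Each of these profiles occurs in the Cauchy and Cauchy–Dirichlet problems.

**Theorem 1.2 (Type I finite-time blow-up).** *Let $\Omega$ be $\mathbb R^2$ or a smooth bounded domain. Let $\xi_1,\dots,\xi_k\in\Omega$ be distinct, let $\bar u\in C_c^\infty(\mathbb R^2;\mathbb R^3)$, and fix $n\ge n_0$. There is $\gamma\in(\frac14,\frac12)$ with the following property.*

*For every small $T>0$ there is a smooth $u_0$, equal to $\bar u$ outside prescribed neighbourhoods of the $\xi_j$, such that the solution of (1.1) with $u(\cdot,0)=u_0$ and $u=\bar u$ on $\partial\Omega$ exists on $[0,T)$. Away from the $\xi_j$, both $u$ and $\nabla u$ stay bounded. Near $\xi_j$, the difference $u-u^*(\cdot-\xi_j,t)$ is bounded and*
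$$|\nabla u(x,t)-\nabla u^*(x-\xi_j,t)|\le C\big(|x-\xi_j|+\sqrt{T-t}\big)^{2\gamma-1}.\tag{1.3}$$
*Moreover, as $t\to T$,*
$$\|\nabla u(\cdot,t)\|_\infty\asymp\frac1{\sqrt{T-t}},\qquad\int_\Omega|\nabla u|^2=\pi k(A_n^2+b_n^2)\log\frac1{T-t}+O(1),\qquad E_H[u(\cdot,t)]\to-\infty.$$

**Remark 1.3.**

- No bubble forms, since every rescaling at a scale $o(\sqrt{T-t})$ has gradient tending to zero. The image is a tube of radius $A_n$ whose cap escapes to infinity. The final map is neither bounded nor in $H^1_{\rm loc}$. Thus the bubbling description in [4, 20] is false without an energy hypothesis.
- It is suggested in [16] that other blow-up mechanisms may occur for the functionals $\frac12\int|\nabla u|^2+\int u^*\mathcal B$, with $\mathcal B$ a two-form on the target. This happens even for a closed target. The first two components of our solutions are bounded. So they descend to a large flat torus $\mathbb T^3$, where they solve the gradient flow for $\mathcal B=2\eta(X_1,X_2)X_1\,dX_2\wedge dX_3$, with $\eta$ a cut-off function.
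- We do not determine whether any of the profiles is stable.

**A roadmap to the construction.** Without the Laplacian, (1.1) is a motion of surfaces whose arrival time is a harmonic function on $\mathbb R^3$. This was observed by Hoppe [9]; see also [2]. The harmonic function
$$T-t=e^{\varepsilon X_3}J_0\big(\varepsilon\sqrt{X_1^2+X_2^2}\big)$$
describes a receding finger for every $\varepsilon>0$. For small $\varepsilon$ the Laplacian is a singular perturbation of this finger.

We construct one solution of the profile equation that is regular at the tip, and one that is bounded at infinity. Their mismatch is exponentially small in $\varepsilon$, and we need it to vanish exactly. We therefore continue both solutions to a complex turning point, where they become two different solutions of a Riccati equation of Airy type. It follows that the mismatch is a nonzero complex number whose argument winds infinitely often as $\varepsilon\to0$. One further real parameter cancels it once in every half turn.

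The comparison near a complex singularity is the idea of Kruskal and Segur [11], made rigorous for Saffman–Taylor fingers by Xie and Tanveer [19]. Continuation along paths on which a phase is monotone is used as in Neishtadt [13]. Theorem 1.2 then follows from the inner–outer gluing method [7, 8], with finitely many unstable modes removed in the spirit of [6].

Section 2 derives the profile system and states the properties of its limit, which are proved in Appendix A. Sections 3 and 4 prove Theorem 1.1. Sections 5 and 6 prove Theorem 1.2.

## 2. Notations and preliminaries

We write $\langle z\rangle=1+|z|$. The positive zeros of $J_0$ are $j_1<j_2<\cdots$, and $2.4<j_1<2.41$, $j_2>5.5$.

**The profile system.** For $u=(f e^{i\theta},g)$ in polar coordinates $(r,\theta)$, equation (1.1) reads
$$f_t=f_{rr}+\frac{f_r}r-\frac f{r^2}+\frac{2fg_r}r,\qquad g_t=g_{rr}+\frac{g_r}r-\frac{2ff_r}r.$$
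Insert (1.2). From now on $r=|y|$, and we put $\tau=r^2/4$, $P=rG_r$, $Q=rF_r$. Then
$$2\tau F_\tau=Q,\qquad Q_\tau=Q-\frac F\tau\Big(P-\frac12\Big),\qquad P_\tau=P-b+\frac F\tau Q .$$
Set
$$b=\frac12+\frac2\varepsilon,\qquad z=\varepsilon\tau,\qquad\varphi=i\varepsilon F,\qquad p_\pm=\frac\varepsilon2\Big(P-\frac12\mp iQ\Big).\tag{2.1}$$
With $'=d/dz$, the system becomes
$$\varepsilon p_\pm'=\Big(1\pm\frac\varphi z\Big)p_\pm-1,\qquad 2z\varphi'=p_--p_+ .\tag{2.2}$$
Real profiles correspond to $\varphi\in i\mathbb R$ and $p_-=\overline{p_+}$ for $z>0$.

**The limit $\varepsilon=0$.** In this limit $p_\pm=z/(z\pm\varphi)$ and
$$\varphi'=\Phi(z,\varphi):=\frac{\varphi}{z^2-\varphi^2}.$$
The even meromorphic function
$$z(\zeta)=-\zeta\,\frac{I_1(\zeta)}{I_0(\zeta)}\quad\text{satisfies}\quad z_\zeta=\frac{z^2-\zeta^2}{\zeta},\tag{2.3}$$
so its inverse $\zeta(z)$ solves the limit equation. We take the branch that maps $(-\infty,0]$ onto $[0,\infty)$ and $[0,\infty)$ onto $i[0,j_1)$. Put
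$$\mu_\pm=1\pm\frac\zeta z,\qquad v=z+\zeta=z\mu_+.$$

**Lemma 2.1.** *The function $I_0-I_1$ has a zero $\zeta_*=a_*+ih$ with $0<a_*<2$ and $j_1<h<4$, such that the following holds. Let $z_*=-\zeta_*$ and $\Sigma=\{-h\le\operatorname{Im}z\le0\}$. Then $\zeta(z)$ extends continuously to $\Sigma$, with values in the closed first quadrant and $\zeta(z_*)=\zeta_*$. It is holomorphic except at $0$ and $z_*$. Moreover:*

*(a) $\zeta^2=-2z+O(z^2)$ at $0$; $\ \zeta=ij_1(1-1/z)+O(z^{-2})$ as $\operatorname{Re}z\to+\infty$; and $v=\frac12+O(1/z)$ as $\operatorname{Re}z\to-\infty$.*

*(b) As $z\to z_*$, with $\alpha=\arctan(a_*/h)\in(0,\pi/4)$,*
$$v^2=-(z-z_*)(1+o(1)),\qquad\arg\mu_+=\alpha+\tfrac12\arg(z-z_*)+o(1).$$

*(c) $\operatorname{Re}\mu_-\ge1$ on $\Sigma\setminus\{0\}$, and $\mu_+<0$ on $(-\infty,0)$. At all other points of $\Sigma\setminus\{0,z_*\}$, $\operatorname{Im}\mu_+>0$.*

*(d) On the line $\operatorname{Im}z=-h$, $\operatorname{Re}\mu_+$ is positive to the right of $z_*$ and negative to its left.*

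*(e) The number $\chi_*=\int_0^{z_*}\mu_+\,dz$ satisfies $\operatorname{Im}\chi_*>0$.*

The constant in Theorem 1.1 will be $\kappa=2\pi/\operatorname{Im}\chi_*$.

## 3. Approximation and improvement in the complex plane

Throughout Sections 3 and 4, $L$ is a large constant, $\varepsilon$ is small depending on $L$, and
$$\ell=L\varepsilon^{2/3},\qquad\nu=L^{-3/2}.$$
Constants $c,C$ are independent of $\varepsilon$ and $L$. A path is *ascending* for a function $\mu$ if $\operatorname{Re}(\mu\,dz)\ge c|\mu\,dz|$ along it.

### 3.1. Paths and domains

By Lemma 2.1(a), we can fix $X>2$ so that $|\zeta/z|\le\frac12$ for $\operatorname{Re}z\ge X$, and $|\arg(-\mu_+)|\le\pi/8$ for $\operatorname{Re}z\le-X$.

On $\Sigma\cap\{-X-h\le\operatorname{Re}z\le X+1\}$, Lemma 2.1(a)–(c) and compactness give $\arg\mu_+\in[c,\pi]$ and $\arg\mu_-\in[-\pi/2,0]$. Fix a small $\beta>0$ and put $\omega=-\beta-i$. In this part of $\Sigma$, the direction $\omega$ is then ascending for $\mu_+$, and $-\omega$ is ascending for $\mu_-$.

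Next fix a small $\delta>0$, and set
$$z_0=z(i\delta)>0,\qquad z_1=z(\delta)<0,\qquad z_\ell=z_*-\ell\omega .$$
We use three curves.

- $\Gamma$ runs from $z_0$ to $z_1$ along the image of the segment $[i\delta,\delta]$. It then follows the real axis to $z_*-h\omega$, and goes in the direction $\omega$ to $z_\ell$.
- $\Gamma_\infty$ is the polygonal line $z_\ell\to z_*+\ell\to+\infty-ih$.
- $\Gamma_{\rm reg}$ is the polygonal line $z_\ell\to z_*-\ell\to-X-ih\to-X-h$.

All three are ascending for $\mu_+$, and the reverse of $\Gamma$ is ascending for $\mu_-$. On the first arc of $\Gamma$ this holds because $\mu_\pm dz=(\pm2+O(\delta))\,d\zeta$. On the first segments of $\Gamma_\infty$ and $\Gamma_{\rm reg}$, Lemma 2.1(b) places $\arg(\mu_+dz)$ in $[\alpha-\frac\pi4,\alpha]$ and $[\alpha-\frac\pi2,\alpha-\frac\pi4]$ respectively, up to an error $O(\beta)+o(1)$. On the remaining pieces it follows from Lemma 2.1(b)–(d) and the choice of $X$ and $\omega$.

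Let $\Sigma_\infty$ be the closed region bounded by $\Gamma$, $\Gamma_\infty$ and $[z_0,\infty)$. Let $\Sigma_{\rm reg}$ be the closed region bounded by the last segment of $\Gamma$, by $\Gamma_{\rm reg}$ and by the real axis. In the $\zeta$-plane we define three simply connected sets, each with a base point.

- $\mathcal D_0=\{|\operatorname{Re}\zeta|+|\operatorname{Im}\zeta|\le\delta\}$, with base point $\delta$.
- $\mathcal D_{\rm reg}$ is the union of $\mathcal D_0$, of $\zeta(\Sigma_{\rm reg})$ and its reflections in the two axes, and of the real segments joining these pieces. Its base point is $\zeta(-X-h)$.
- $\mathcal D_\infty$ is the union of $\zeta(\Sigma_\infty)$ and its reflection in the imaginary axis. Its base point is $z=+\infty$.

On these sets we regard $z$ and $\mu:=1+\zeta/z$ as functions of $\zeta$. We let $\chi$ be a primitive of $\mu\,dz$.

**Lemma 3.1.** *Every point of each of the three sets is joined to the base point, within the set, by a path that is ascending for $\mu$.*

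*Proof.* In $\mathcal D_0$ take the straight segment to $\delta$. The real $\zeta$-axis, traversed to the right, is also ascending. Since $\mu(-\zeta)=\mu_-(\zeta)$ and $\mu(\bar\zeta)=\overline{\mu(\zeta)}$, it remains to find paths for $\mu_+$ and $\mu_-$ in $\Sigma_{\rm reg}$ and $\Sigma_\infty$.

In $\Sigma_{\rm reg}$, for $\mu_+$, move in the direction $\omega$ to $\Gamma_{\rm reg}$ and follow it. For $\mu_-$, move in the direction $-\omega$ to the real axis, and then follow the real $\zeta$-axis.

In $\Sigma_\infty$, move horizontally to the right if $\operatorname{Re}z\ge X$. Otherwise, for $\mu_+$, move in the direction $\omega$ to $\Gamma\cup\Gamma_\infty$ and follow it. For $\mu_-$, move in the direction $-\omega$ to $\Gamma\cup[z_0,\infty)$, follow $\Gamma$ backwards if it was met, and then follow the positive axis. ∎

### 3.2. Exact solutions near the limit solution

For a function $f$ of $\zeta$, write $f^\sharp(\zeta)=\overline{f(-\bar\zeta)}$. We look for solutions of (2.2) of the form
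$$\varphi=\zeta+\psi,\qquad p_+=\frac z{z+\varphi}+q,\qquad p_-=p_+^\sharp,\qquad\psi^\sharp=-\psi .$$
Here $\psi$ and $q$ are continuous on the set and holomorphic in its interior. On $\mathcal D_0$ and $\mathcal D_{\rm reg}$ we also require that they commute with complex conjugation. There $\psi$ is odd and $q^\sharp(\zeta)=q(-\zeta)$. In all cases the solution is a real profile for $z>0$.

Define
$$m=\min\{1,|z-z_*|^{1/2},|z-\bar z_*|^{1/2}\},\qquad W=\frac{\varepsilon}{m^4\langle z\rangle^2},\qquad\|(\psi,q)\|=\sup\frac{m^2|\psi|}\varepsilon+\sup\frac{|q|}W .$$
On all three sets,
$$\varepsilon m^{-3}\le C\nu.\tag{3.1}$$
We impose one side condition, depending on a real datum $\sigma$:

- on $\mathcal D_{\rm reg}$, $q=0$ at the base point;
- on $\mathcal D_0$, $q=\sigma$ at the base point;
- on $\mathcal D_\infty$, $\psi(z_0)=i\sigma$.

**Proposition 3.2.** *Given $M_0$, let $M$ and then $L$ be large, and let $\varepsilon$ be small. For $|\sigma|\le M_0\varepsilon$, each of the three problems has a unique solution with $\|(\psi,q)\|\le M$. It depends continuously on $(\sigma,\varepsilon)$. If $[\,\cdot\,]$ denotes the change caused by changing $\sigma$ by $s$, then*
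$$\|([\psi],[q])\|\le C|s|/\varepsilon,\qquad\text{and on }\mathcal D_0\text{ also}\quad|[\psi]|\le C\varepsilon|s|.\tag{3.2}$$

*Proof.* **Step 1: the equations.** System (2.2) is equivalent to
$$\varepsilon q'=\mu q+R,\qquad\psi'=\Phi_\varphi(z,\zeta)\psi+\frac{q^\sharp-q}{2z}+N,\tag{3.3}$$
where
$$R=\frac{\psi q}z-\varepsilon\,\frac{\varphi-z\Phi(z,\varphi)-\frac12(q^\sharp-q)}{(z+\varphi)^2},\qquad N=\Phi(z,\varphi)-\Phi(z,\zeta)-\Phi_\varphi(z,\zeta)\psi .$$

Let $\|(\psi,q)\|\le M$ and $|\zeta|\ge\delta/2$. By (3.1), $|\psi|\le CM\nu m$. Hence $|z\pm\varphi|\ge cm\langle z\rangle$, and at most one of these two quantities is small. Also $|\mu|\ge cm$. It follows that
$$|R/\mu|\le(C+C_M\nu)W,\qquad|N|\le C_M\nu W.\tag{3.4}$$
The Lipschitz constants of $R/(\mu W)$ and $N/W$ with respect to $\|\cdot\|$ are at most $C_M\nu$. On $\mathcal D_0$ we have $m=1$, and $\nu$ may be replaced by $\varepsilon$.

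In the disc $|\zeta|\le\delta/2$, Schwarz's lemma gives $\varphi/\zeta=1+O(\varepsilon)$, and $q^\sharp-q$ vanishes at $0$. So $R/\mu$, $\zeta N$ and $\zeta(q^\sharp-q)/z$ are holomorphic there. By the maximum principle they satisfy in the disc the bounds, and the Lipschitz bounds, that hold on its boundary.

**Step 2: the fast equation.** Define
$$\tilde q(z)=-\frac1\varepsilon\int_z^{\rm base}e^{(\chi(z)-\chi(z'))/\varepsilon}R(z')\,dz',$$
adding $\sigma e^{(\chi(z)-\chi(z_1))/\varepsilon}$ on $\mathcal D_0$. The integral does not depend on the path, and we use the path of Lemma 3.1 with parameter $\lambda=\int|\mu\,dz|$.

The kernel is at most $e^{-c\lambda/\varepsilon}$. By (3.1),
$$|d\log W|\le Cm^{-2}|dz|\le C\nu\,d\lambda/\varepsilon .$$
For small $\nu$, the integral term is therefore bounded by $CW\sup|R/(\mu W)|$. Thus $|\tilde q|\le C_1W$, where $C_1$ depends on $M_0$ but not on $M$.

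**Step 3: the slow equation.** The homogeneous equation for $\psi$ has the solution $\psi_0=(I_0^2z_\zeta)^{-1}$. This is seen by replacing $I_0$ by $I_0+cK_0$ in (2.3) and differentiating in $c$. The function $\psi_0$ is odd, has a simple pole at $\zeta=0$, and satisfies $|\psi_0|\asymp m^{-1}$ for $|\zeta|\ge\delta/2$. Define
$$\tilde\psi=\psi_0\int\psi_0^{-1}\Big(\frac{\tilde q^\sharp-\tilde q}{2z}+N\Big)dz .$$
On $\mathcal D_0$ and $\mathcal D_{\rm reg}$ we integrate from $\zeta=0$, so that $\tilde\psi$ is holomorphic and odd. On $\mathcal D_\infty$ we integrate from $z_0$ and add $i\sigma\psi_0/\psi_0(z_0)$.

Choose paths that approach $z_*$ or $\bar z_*$ radially. Along them $\int m^{-3}\langle z\rangle^{-2}|dz|\le C/m$, where $m$ is evaluated at the endpoint. Hence $|\tilde\psi|\le C_2\varepsilon m^{-2}$, with $C_2$ independent of $M$.

**Step 4: the fixed point.** The map $(\psi,q)\mapsto(\tilde\psi,\tilde q)$ preserves the symmetries. If $M\ge C_1+C_2$ and $\nu$ is small, it is a contraction of the ball of radius $M$. This gives existence, uniqueness and the first bound in (3.2).

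On $\mathcal D_0$ that bound gives $|[\psi]|+|[q]|\le C|s|$. Steps 1 and 2 then give
$$|[q]|\le|s|e^{-c|\zeta-\delta|/\varepsilon}+C\varepsilon|s|,\qquad|\zeta[N]|\le C\varepsilon|s| .$$
Integrating along rays in Step 3 gives $|[\psi]|\le C\varepsilon|s|$.

The argument is unchanged if $\ell$ is multiplied by a factor in $[\frac12,2]$. By uniqueness, the solutions for different $\ell$ agree on their common domain. We may thus freeze $\ell$ for nearby values of $\varepsilon$. Continuity in $(\sigma,\varepsilon)$ follows from uniqueness and the Arzelà–Ascoli theorem. ∎

## 4. Selection of the parameter: proof of Theorem 1.1

We apply Proposition 3.2 three times, enlarging $M_0$ and $M$ each time.

- $(\varphi^{\rm reg},p^{\rm reg}_\pm)$ is the solution on $\mathcal D_{\rm reg}$.
- For real $|s|\le\varepsilon$, $(\varphi^s,p^s_\pm)$ is the solution on $\mathcal D_0$ with $q(\delta)=q^{\rm reg}(\delta)+s$. For $s=0$ it is the restriction of the first solution.
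- $(\varphi^{\infty,s},p_\pm^{\infty,s})$ is the solution on $\mathcal D_\infty$ with $\varphi^{\infty,s}(z_0)=\varphi^s(z_0)$.

Define the mismatch
$$\mathcal M(s,\varepsilon)=p_+^{\infty,s}(z_1)-p_+^s(z_1).$$
By (3.2), the datum of the third problem changes by $O(\varepsilon|s|)$ as $s$ moves away from $0$. Therefore
$$\mathcal M(s,\varepsilon)=\mathcal M(0,\varepsilon)-s+O(\varepsilon|s|).\tag{4.1}$$

**Lemma 4.1.** *Consider two of these solutions on an initial arc of $\Gamma$, with the same value of $\varphi$ at $z_0$. Let $D_\pm$ be the difference of their components $p_\pm$. If $L$ is large, then either the solutions coincide, or $D_+$ does not vanish on the arc and*
$$\frac{D_+'}{D_+}=\frac{\mu_+}\varepsilon+O(m^{-2}).\tag{4.2}$$

*Proof.* Let $E$ be the difference of the components $\varphi$. On $\Gamma$ we have $|z|\ge c$, $|p_\pm|\le C/m$ and $|\psi|\le C\varepsilon m^{-2}$. So (2.2) gives
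$$\varepsilon D_\pm'=\big(\mu_\pm+O(\varepsilon m^{-2})\big)D_\pm+O(m^{-1})E,\qquad E'=\frac{D_--D_+}{2z}.$$
At $z_0$ we have $E=0$ and $D_-=\overline{D_+}$. If $D_+(z_0)=0$, the solutions coincide.

Otherwise, we claim that for a large constant $K$ the inequalities
$$|D_-|<2|D_+|,\qquad|E|<K\varepsilon m^{-1}|D_+|\tag{4.3}$$
persist along $\Gamma$. While they hold, (4.2) holds with error $C(1+K)m^{-2}$. By (3.1), if $K\nu$ is small, both $\log|D_+|$ and $\log(m^{-1}|D_+|)$ then increase at a rate of at least $cm/\varepsilon$ per unit length.

Suppose the first inequality in (4.3) became an equality. Since $\operatorname{Re}(\mu_-dz)\le0$, the rate of increase of $\log|D_-|$ there would be at most $C(1+K)m^{-2}$. If the second became an equality, the rate of increase of $\log|E|$ would be at most $Cm/(K\varepsilon)$. Both rates are less than $cm/\varepsilon$ if we take $K$ large and then $\nu$ small. This proves the claim. ∎

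We now fix $L$.

**Lemma 4.2.** *As $\varepsilon\to0$, the quantity $\varepsilon^{1/3}\big(p_+^{\infty,0}-p_+^{\rm reg}\big)(z_\ell)$ converges to a nonzero limit.*

*Proof.* For either solution, set
$$z=z_*+\varepsilon^{2/3}Z,\qquad\hat v=\varepsilon^{-1/3}(z+\varphi),\qquad\hat p_\pm=\varepsilon^{1/3}p_\pm .$$
Take the closed upper half plane, remove the triangle with vertices $\pm L$ and $Z_0=-L\omega$, and cut along the ray $[1,\infty)Z_0$. In the variable $Z$, the regions $\Sigma_{\rm reg}$ and $\Sigma_\infty$ exhaust the left and right parts of this set.

Let $v_0(Z)$ be the branch of $\sqrt{-Z}$ with $\arg(v_0/z_*)=\alpha+\frac12\arg Z$. Proposition 3.2 and Lemma 2.1(b) give, locally uniformly,
$$|\hat v-v_0|\le M|Z|^{-1}+o(1),\qquad|\hat p_\pm|\le C|Z|^{-1/2}.\tag{4.4}$$
The equations become
$$\partial_Z\hat p_+=\frac{\hat v\hat p_+}z-1,\qquad\partial_Z\hat v=\varepsilon^{1/3}+\frac{\hat p_--\hat p_+}{2z},\qquad\Big(1-\frac\varphi z\Big)\hat p_-=\varepsilon^{1/3}(1+\partial_Z\hat p_-).$$
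Hence $\hat v$ and $\hat p_+$ are locally equi-Lipschitz up to the boundary. Since $1-\varphi/z\to2$, Cauchy's estimates show that $\hat p_-\to0$ in the interior.

Any subsequential limit therefore satisfies
$$\partial_Z\hat p_+=\frac{\hat v\hat p_+}{z_*}-1,\qquad\partial_Z\hat v=-\frac{\hat p_+}{2z_*} .$$
So $\hat p_++\hat v^2+Z$ is constant. By (4.4) it tends to $0$ at infinity, and thus
$$\hat p_+=-Z-\hat v^2,\qquad2z_*\partial_Z\hat v=\hat v^2+Z .$$
Consequently $\hat v=-2z_*\mathcal A_Z/\mathcal A$, where $\mathcal A$ is a nonzero entire solution of
$$4z_*^2\mathcal A_{ZZ}+Z\mathcal A=0.\tag{4.5}$$

On the real axis, $\operatorname{Re}(v_0/z_*)$ is a positive multiple of $|Z|^{1/2}$ for $Z>0$ and a negative multiple for $Z<0$. By (4.4), the function $\mathcal A^\infty$ obtained on the right decays exponentially as $Z\to+\infty$, together with its derivative. Likewise $\mathcal A^{\rm reg}$ decays as $Z\to-\infty$. By constancy of the Wronskian, each is unique up to a factor. So the limits do not depend on the subsequence.

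If $\mathcal A^\infty$ and $\mathcal A^{\rm reg}$ were proportional, (4.5) would give
$$4z_*^2\int_{\mathbb R}|\mathcal A_Z|^2=\int_{\mathbb R}Z|\mathcal A|^2.$$
This is impossible because $z_*^2\notin\mathbb R$. Hence $\hat v^\infty(Z_0)\ne\hat v^{\rm reg}(Z_0)$. Also $\hat v^\infty+\hat v^{\rm reg}\neq0$ at $Z_0$, by (4.4) and since $L$ is large. The limit in the statement is $(\hat v^{\rm reg})^2-(\hat v^\infty)^2$ at $Z_0$, which is nonzero. ∎

**Proof of Theorem 1.1.**

**Step 1: winding of the mismatch.** By Lemmas 4.1 and 4.2, $\mathcal M(0,\varepsilon)\neq0$. Integrate (4.2) from $z_1$ to $z_\ell$. We have
$$\int_\Gamma m^{-2}|dz|=O(\log\tfrac1\varepsilon),\qquad\int_{z_\ell}^{z_*}\mu_+dz=O(\varepsilon).$$
With Lemma 4.2, this gives a branch of the logarithm, continuous in $\varepsilon$, with
$$\log\mathcal M(0,\varepsilon)=-\frac1\varepsilon\int_{z_1}^{z_*}\mu_+\,dz+O\Big(\log\frac1\varepsilon\Big).$$
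The integral has positive real part, since $\Gamma$ is ascending. Its imaginary part is $\operatorname{Im}\chi_*$, since $\mu_+$ is real on the negative axis. Thus $\mathcal M(0,\varepsilon)$ is exponentially small, and its argument satisfies
$$\vartheta(\varepsilon)=-\frac{\operatorname{Im}\chi_*}\varepsilon+O\Big(\log\frac1\varepsilon\Big).$$

**Step 2: zeros of the mismatch.** For large $n$, let $\varepsilon_n'$ be the largest small $\varepsilon$ with $\vartheta(\varepsilon)=-\frac\pi2-n\pi$. It exists by Lemma 2.1(e). The sequence $\varepsilon_n'$ decreases, and
$$\frac1{\varepsilon_n'}=\frac{n\pi}{\operatorname{Im}\chi_*}+O(\log n).$$
Put $s=\varsigma|\mathcal M(0,\varepsilon)|$ with $|\varsigma|\le2$. By (4.1),
$$\frac{\mathcal M(s,\varepsilon)}{|\mathcal M(0,\varepsilon)|}=e^{i\vartheta(\varepsilon)}-\varsigma+O(\varepsilon).$$
The real part has opposite signs on the sides $\varsigma=\pm2$. The imaginary part has opposite signs on the sides $\varepsilon=\varepsilon_n'$ and $\varepsilon=\varepsilon_{n+1}'$. By the Poincaré–Miranda theorem, $\mathcal M$ has a zero $(s_n,\varepsilon_n)$ with $\varepsilon_{n+1}'<\varepsilon_n<\varepsilon_n'$.

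By Lemma 4.1, the solutions on $\mathcal D_0$ and $\mathcal D_\infty$ then coincide at $z_0$. Together they form a real solution of (2.2) on $(0,\infty)$. The corresponding parameter is $b_n=\frac12+2/\varepsilon_n=\kappa n+O(\log n)$.

**Step 3: behaviour at the two ends.** Near $\zeta=0$, $\varphi$ is odd and $p_++p_-$ is even in $\zeta$. So $F/r$ and $P$ are analytic functions of $r^2$. Write $\varphi=c\zeta+\cdots$ and $p_+=c_0+c_1\zeta+\cdots$, where $c=1+O(\varepsilon)$. Then (2.2) gives $\varepsilon c_1=2cc_0$ and $c=-2c_1$. Hence $c_0=-\varepsilon/4$, which by (2.1) means $P(0)=0$. So $G$ is analytic in $r^2$, and $U$ is real analytic on $\mathbb R^2$.

As $z\to+\infty$, we have $p_\pm=1+O(1/z)$ and $\varphi'=O(z^{-2})$, and the limit of $\varphi$ is $ij_1+O(\varepsilon)$. Thus $F-A$, $P-b$ and $Q$ are $O(r^{-2})$, with $A=j_1/\varepsilon+O(1)$. We normalize the additive constant in $G$. Since $r^2|\nabla U|^2=F^2+P^2+Q^2$, the theorem follows. ∎

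## 5. The gluing system and its linear theory

Fix a profile $U$, and let $u^*$ be given by (1.2). Then
$$|\nabla u^*(x,t)|\le\frac{C}{|x|+\sqrt{T-t}},\tag{5.1}$$
and $u^*$ is bounded on each fixed annulus about $0$, uniformly for small $T$ and $0\le t<T$.

Choose $r_0$ so that the discs $B_{4r_0}(\xi_j)$ are disjoint and lie in $\Omega$ and in the prescribed neighbourhoods. Take cut-off functions $\eta_j$ and $\tilde\eta_j$, equal to $1$ on $B_{2r_0}(\xi_j)$ and $B_{r_0}(\xi_j)$, and supported in $B_{3r_0}(\xi_j)$ and $B_{2r_0}(\xi_j)$ respectively. We seek
$$u=\Psi+\sum_j\eta_ju_j,\qquad u_j=u_j^*+\phi_j,\qquad u_j^*=u^*(\cdot-\xi_j,t).$$
Put $\mathcal K_j=\tilde\eta_j[\mathcal N(u_j+\Psi)-\mathcal N(u_j)]$. Then $u$ solves (1.1) provided that
$$\partial_t\phi_j=\Delta\phi_j+D\mathcal N(u_j^*)\phi_j+\mathcal H_j\quad\text{in }\mathbb R^2\times(0,T),\tag{5.2}$$
$$\partial_t\Psi=\Delta\Psi+\mathcal G\quad\text{in }\Omega\times(0,T),\tag{5.3}$$
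where
$$\mathcal H_j=\mathcal N(\phi_j)+\mathcal K_j,\qquad\mathcal G=\mathcal N(u)-\sum_j\big(\eta_j\mathcal N(u_j)+\mathcal K_j-2\nabla\eta_j\cdot\nabla u_j-u_j\Delta\eta_j\big).$$
We impose $\Psi=\bar u$ at $t=0$ and on $\partial\Omega$. Note that $\mathcal G=0$ on each $B_{r_0}(\xi_j)$.

Below, $C_0$ denotes the continuous functions on $\mathbb R^2$ that vanish at infinity.

**Proposition 5.1.** *There are $\gamma\in(\frac14,\frac12)$ and $C$, independent of $T$, with the following property. Let $\mathcal H\in C([0,T);C_0)$ satisfy $|\mathcal H|\le K(T-t)^{\gamma-1}$. Then*
$$\phi_t=\Delta\phi+D\mathcal N(u^*)\phi+\mathcal H$$
*has a solution, linear in $\mathcal H$, with $\phi(\cdot,0)\in C_c^\infty$, $\nabla\phi\in C([0,T);C_0)$ and*
$$\|\phi\|_{\rm in}:=\sup\big((T-t)^{\frac12-\gamma}|\nabla\phi|+T^{-\gamma}|\phi|\big)\le CK.$$

*Proof.* By scaling we may take $T=1$. Set $y=x/\sqrt{1-t}$, $s=-\log(1-t)$, $V=\sqrt{1-t}\,\nabla\phi$ and $f=(1-t)\mathcal H$. Then $|f|\le Ke^{-\gamma s}$ and
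$$V_s=\Delta V-\tfrac12y\cdot\nabla V-\tfrac12V+\nabla(BV+f),$$
where $B(y)$ is a smooth matrix with $|B|\le C\langle y\rangle^{-1}$.

Let $\mathcal X$ be the closure of $\nabla C_c^\infty$ in the supremum norm. For $B=0$ the semigroup on $\mathcal X$ is
$$S_0(s)V=e^{-s/2}\big(e^{(1-e^{-s})\Delta}V\big)(e^{-s/2}\,\cdot\,).$$
It has norm at most $e^{-s/2}$, and $\|S_0(s)\nabla f\|\le Cs^{-1/2}\|f\|$ for $f\in C_0$ and $s\le1$. Duhamel's formula defines the semigroup $S(s)$ that includes $B$, and $S(s)$ obeys the same smoothing bound.

The operator
$$S(1)-S_0(1)=\int_0^1S_0(1-\sigma)\nabla\big(BS(\sigma)\,\cdot\,\big)\,d\sigma$$
is compact. Indeed, the part with $\sigma$ near $1$ has small norm. The rest maps the unit ball to an equicontinuous family that decays uniformly at infinity. So outside the closed disc of radius $e^{-1/2}$, the spectrum of $S(1)$ consists of isolated eigenvalues of finite multiplicity.

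Choose $\gamma\in(\frac14,\frac12)$ so that there is no spectrum on the circle of radius $e^{-\gamma}$. Let $\Pi$ be the finite-rank spectral projection for the exterior of this circle. For some $\gamma_1<\gamma<\gamma_2$ and all $s\ge0$,
$$\|S(-s)\Pi\|\le Ce^{\gamma_1s},\qquad\|S(s)(1-\Pi)\|\le Ce^{-\gamma_2s}.$$
By density there is a finite-dimensional space $\mathcal V\subset C_c^\infty$ that $\Pi\nabla$ maps isomorphically onto the range of $\Pi$. Choose $\phi(\cdot,0)\in\mathcal V$ with
$$\Pi\nabla\phi(\cdot,0)=-\int_0^\infty S(-\sigma)\Pi\nabla f(\sigma)\,d\sigma,\qquad\text{where }\ \Pi\nabla f:=S(-1)\Pi S(1)\nabla f .$$
Duhamel's formula gives $\|V(s)\|\le CKe^{-\gamma s}$.

Finally, recover $\phi$ from the heat equation with right-hand side $(1-t)^{-1}(BV+f)$. This is bounded by $CK(1-t)^{\gamma-1}$, so $|\phi|\le CK$. ∎

## 6. Solving the gluing system: proof of Theorem 1.2

**Step 1: existence.** Consider the set where $\|\phi_j\|_{\rm in}\le1$ and $|\Psi-\bar u|+|\nabla(\Psi-\bar u)|\le1$. By (5.1), and since $\mathcal G$ vanishes near the points $\xi_j$,
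$$|\mathcal H_j|\le C\big(T^\gamma+T^{\frac12-\gamma}\big)(T-t)^{\gamma-1},\qquad|\mathcal G|\le C(T-t)^{2\gamma-1}.$$
The same bounds hold for the Lipschitz constants.

Solve (5.2) by Proposition 5.1. Solve (5.3) with the Dirichlet heat semigroup of $\Omega$, which satisfies $\|\nabla e^{t\Delta}f\|_\infty\le Ct^{-1/2}\|f\|_\infty$ for $t\le1$. Since $\gamma>\frac14$,
$$\int_0^t(t-\sigma)^{-1/2}(T-\sigma)^{2\gamma-1}d\sigma\le CT^{2\gamma-\frac12}.\tag{6.1}$$
For small $T$ we obtain a contraction. Its fixed point gives a solution $u$ of (1.1), smooth for $0<t<T$ by parabolic regularity. The initial value is
$$u_0=\bar u+\sum_j\eta_j\big(u_j^*+\phi_j\big)(\cdot,0),$$
which is smooth. From now on, constants may depend on $T$.

**Step 2: the estimate (1.3).** Take $\xi_j=0$. For $|x|^2\le T-t$, (1.3) follows from the bound on $\|\phi_j\|_{\rm in}$.

In general, $(\partial_t-\Delta)\phi_j$ at time $\sigma$ is bounded by
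$$\frac{C(T-\sigma)^{\gamma-\frac12}}{|x|+\sqrt{T-\sigma}}+C(T-\sigma)^{2\gamma-1}.$$
In two dimensions, Gaussian averages of $1/|x|$ are at most $C/|x|$. Duhamel's formula and (6.1) therefore give
$$|\nabla\phi_j(x,t)|\le C+C\int_0^\infty\frac{\tau^{\gamma-1}}{|x|+\sqrt\tau}\,d\tau\le C\big(1+|x|^{2\gamma-1}\big).$$
This proves (1.3). It also shows that $\nabla u$ is bounded away from the points $\xi_j$. The rate for $\|\nabla u\|_\infty$ follows.

**Step 3: the energies.** By (1.3), (5.1) and Theorem 1.1,
$$\int_{B_{r_0}(\xi_j)}|\nabla u|^2=\int_{B_{r_0}}|\nabla u^*|^2+O(1)=\pi(A_n^2+b_n^2)\log\frac1{T-t}+O(1).$$
If $\Omega$ is bounded, the rest of the Dirichlet energy is bounded by Step 2.

If $\Omega=\mathbb R^2$, then on each $[0,T']$ with $T'<T$ the map $u$ solves a linear system with bounded coefficients and compactly supported data. So it decays rapidly in $x$. Let $\eta$ vanish near the points $\xi_j$ and equal $1$ outside the discs $B_{r_0}(\xi_j)$. Since $\nabla u$ is bounded on the support of $\eta$,
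$$\frac d{dt}\int\eta^2|\nabla u|^2\le C\int\eta^2|\nabla u|^2+C.$$
So the rest of the energy is bounded in this case too.

Finally, by (1.3) and interior regularity, $(T-t)\,u_t(\xi_j+\sqrt{T-t}\,y,t)$ converges locally uniformly to $\frac12(y\cdot\nabla U-b_ne_3)$. This limit is nonzero at $y=0$. Hence, for $t$ near $T$,
$$\frac d{dt}E_H[u]=-\int|u_t|^2\le-\frac c{T-t},$$
and $E_H\to-\infty$. ∎

## Appendix A. Proof of Lemma 2.1

The expansion $I_1/I_0=\sum_k2\zeta/(\zeta^2+j_k^2)$ shows that $\operatorname{Re}(I_1/I_0)>0$ for $\operatorname{Re}\zeta>0$. Set
$$\rho=\frac\zeta z=-\frac{I_0}{I_1},\qquad w=\frac{I_0-I_1}{I_0+I_1}=\frac{\rho+1}{\rho-1}.$$
For $\operatorname{Re}\zeta>0$ we have $\operatorname{Re}\rho<0$ and $|w|<1$. Also $|w|=1$ on the imaginary axis, and $w>0$ on $[0,\infty)$. From (2.3),
$$w_\zeta=-2w+\frac{1-w^2}{2\zeta},\qquad v_\zeta=1-2v+\frac{v^2}\zeta,\tag{A.1}$$
and, as functions of $z$,
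$$\rho'=\frac{\rho}{z^2(1-\rho^2)}-\frac\rho z,\qquad v'=1+\frac1{2(z-\zeta)}-\frac1{2v}.\tag{A.2}$$

**Step 1: the zeros of $w$ in the first quadrant.** Along a curve on which $w\in[-1,0]$, (A.1) gives
$$\frac{d\zeta}{dw}=\frac{A+iB}{A^2+B^2},\qquad A=2|w|+\frac{(1-w^2)\operatorname{Re}\zeta}{2|\zeta|^2},\qquad B=\frac{(1-w^2)\operatorname{Im}\zeta}{2|\zeta|^2}.$$
Both coordinates of $\zeta$ increase with $w$. Start at a zero of $w$ in the open quadrant and decrease $w$. The curve cannot meet either axis before $w=-1$, where it ends at a zero $ij_k$ of $I_0$. So every zero of $w$ in the quadrant is the endpoint of the unique such curve issuing from some $ij_k$.

Consider the curve from $ij_1$. While $\operatorname{Re}\zeta\le2$ and $\operatorname{Im}\zeta\le4$, we have $B\ge(1-w^2)/10$. The increments of $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$ are therefore at most
$$\int_0^1\min\Big\{\frac1{2x},\frac5{1-x^2}\Big\}dx<1.7,\qquad\int_0^1\min\Big\{\frac1{4x},\frac{10}{1-x^2}\Big\}dx<1.2 .$$
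To check these bounds, split the integrals at $x=0.1$ and $x=0.025$. So the curve reaches a zero $\zeta_*=a_*+ih$ with $0<a_*<2$ and $j_1<h<4$. All other zeros in the quadrant have imaginary part greater than $j_2>5.5$.

**Step 2: the strip.** The function $z$ is a decreasing analytic diffeomorphism of $\zeta^2\in(-j_1^2,\infty)$ onto $\mathbb R$. It has a simple pole at $\zeta=ij_1$, and $z=-\zeta+\frac12+O(1/\zeta)$ as $\operatorname{Re}\zeta\to\infty$ in horizontal strips. This gives (a). It also shows that $\zeta(z)$ is holomorphic just below the real axis, and near both ends of any horizontal strip.

Let $h'$ be the largest width such that $\zeta(z)$ is holomorphic in $-h'<\operatorname{Im}z<0$. Its values lie in the open first quadrant, because $z$ is real or infinite on the axes. It is bounded on bounded sets, because $|\zeta'|\le2/|\zeta|$ when $|\zeta|\ge2|z|$.

At a point of the lower edge, the cluster set of $\zeta$ is connected and discrete, so $\zeta$ has a limit there. The point is regular unless $z_\zeta=0$ at this limit, that is, unless $w=0$ and $z=-\zeta$. By Step 1, either $h'=h$ and $z_*$ is the only singular point on the edge, or $h'>5.5$.

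To exclude the second case, consider the ray $\zeta_*+[0,\infty)$. By (A.1), the disc $|v-\frac12|\le\frac12$ is invariant along it: on the boundary of the disc, the derivative of $|v-\frac12|$ is at most $-1+1/2.4$. So $|\operatorname{Im}z+h|\le\frac12$ on the ray. If $h'>5.5$, the identity $\zeta(z(\zeta))=\zeta$ would hold far out on the ray, and hence at $\zeta_*$. This contradicts $z_\zeta(\zeta_*)=0$. Thus $h'=h$.

**Step 3: proof of (b) and (c).** We have $\operatorname{Re}\mu_-=1-\operatorname{Re}\rho\ge1$. On the negative axis $\rho<-1$, and $\rho'<0$ because $(\log I_0)_{\zeta\zeta}>0$. On the positive axis $\operatorname{Im}\rho>0$. Together with (a), and with $\rho=-2/\zeta+O(\zeta)$ at the origin, this gives $\operatorname{Im}\rho>0$ just below the real axis and near both ends of $\Sigma$.

Suppose that $\operatorname{Im}\rho$ vanishes at a point $z\ne z_*$ of $\Sigma$ below the real axis, and take such a point of least depth. There $\rho'$ is real and nonnegative. Also $\rho<0$, and $\operatorname{Re}z<0$ because $\operatorname{Re}\zeta>0$.

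Write $S=1/z$. The imaginary part of the first equation in (A.2) gives $1-\rho^2=2\operatorname{Re}S$. Its real part then gives
$$\rho'=-\frac{\rho|S|^2}{2\operatorname{Re}S}<0,$$
a contradiction. This proves (c).

Since $z_{\zeta\zeta}(\zeta_*)=-2$, we have $v^2=-(z-z_*)(1+o(1))$. This determines $\arg\mu_+$ modulo $\pi$, and (c) fixes the branch. So (b) holds.

**Step 4: proof of (d).** Write $z=-a-ih$. By (b), the assertion holds for $a$ near $a_*$. We treat three ranges of $a$.

*The range $0\le a\le2$.* It suffices to show that $\operatorname{Re}\rho'>0$ at every zero of $\operatorname{Re}\mu_+$ with $a\neq a_*$. Indeed, the first zero on either side of $z_*$ would have $\operatorname{Re}\rho'\le0$.

At such a zero, $\rho=-1+is$ with $s>0$. Put $x=sh$ and $\Lambda=1+a^2/h^2\le1.7$. By (A.2),
$$|z|^4\operatorname{Re}\rho'=\frac{a^2-h^2}{s^2+4}+\frac{2ah(2+s^2)}{s(s^2+4)}+(x-a)|z|^2\ \ge\ h^2\Big(\frac ax+\Lambda(x-a)-\frac14\Big).$$
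We check that the last bracket is positive.

- If $x\le a$ and $\Lambda a\le\frac34$, it is at least $\Lambda x$.
- If $x\le a$ and $\frac34\le\Lambda a\le3.4$, it is at least $\frac34-(\sqrt{\Lambda a}-1)^2>0$.
- If $x>a$, it is at least $\min\{x,1\}-\frac14$, which is positive when $x>\frac14$.

The remaining case $a<x\le\frac14$ does not occur. It would give $\operatorname{Re}\zeta=a+x\le\frac12$, $\operatorname{Im}\zeta=h-sa>2$ and $|w|\le s/2<0.06$. But along the horizontal segment from the imaginary axis to $\zeta$, (A.1) shows that the derivative of $|w|$ is at least $-2|w|-\frac12$. Hence $|w|\ge\frac5{4e}-\frac14>0.2$, a contradiction.

*The range $a\le0$.* Here $\operatorname{Re}v>0$, and $\operatorname{Im}v\to j_1-h<0$ as $\operatorname{Re}z\to+\infty$. At a zero of $\operatorname{Im}v$, (A.2) gives $\operatorname{Im}v'=\operatorname{Im}\frac1{2(z-\zeta)}>0$. So there is no rightmost zero, and $\operatorname{Im}v<0$ throughout. Therefore
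$$|z|^2\operatorname{Re}\mu_+=-a\operatorname{Re}v-h\operatorname{Im}v>0.$$

*The range $a\ge2$.* For $a>a_*$,
$$\frac{dv}{da}=\frac1{2v}-1-\frac1{2(2z-v)}.$$
By (b), $v$ starts inside the sector $\{|v|\le0.6,\ |\operatorname{Im}v|\le\frac12\operatorname{Re}v\}$, and $v\neq0$ for $a>a_*$. In this sector the last term has modulus at most $0.12$. On the arc $|v|=0.6$, the radial component of $dv/da$ is at most $-\frac16\cdot\frac2{\sqrt5}+0.12<0$. On the two straight sides, its inward component is at least $\frac23-\frac1{\sqrt5}-0.12>0$. So $v$ stays in the sector. For $a\ge2>h/2$ we conclude that
$$|z|^2\operatorname{Re}\mu_+\le\Big(\frac h2-a\Big)\operatorname{Re}v<0.$$

**Step 5: proof of (e).** The primitive $\int_0^z\mu_+\,dz$ is real on the negative axis, and $\mu_+=O(1/z)$ at the left end of $\Sigma$. Hence its imaginary part tends to $0$ at that end. Integrating along the lower edge and using (c),
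$$\operatorname{Im}\chi_*=\int_{-\infty}^{-a_*}\operatorname{Im}\mu_+(x-ih)\,dx>0.\qquad∎$$
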